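# A polylogarithmic approximation for the crossing number of bounded-degree graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time $(\Delta\log n)^{O(1)}$-approximation for the crossing number of $n$-vertex graphs of maximum degree $\Delta$. The best previous ratio was $2^{O((\log n)^{7/8}\log\log n)}\Delta^{O(1)}$. The main step is a polylogarithmic approximation for crossing number with a rotation system, valid for all degrees and with no additive term. The method also shows that the crossing number of every graph is near-linear in its odd crossing number.

## 1. Introduction

The crossing number $\operatorname{cr}(G)$ is the least number of crossings in a drawing of $G$. In the problem MCNwRS we are given an $m$-edge multigraph and a cyclic order of the edges at each vertex. The drawing must realize each order, either clockwise or counterclockwise. Write OPT for the optimum.

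**Previous results.** Kawarabayashi and Sidiropoulos [KS] approximated the crossing number within $\sqrt n\,(\Delta\log n)^{O(1)}$. Chuzhoy, Mahabadi and Tan [CMT] reduced the problem to MCNwRS and obtained the ratio $n^{1/2-\varepsilon}\Delta^{O(1)}$. The best known results are those of Chuzhoy and Tan [CT]. They solve MCNwRS with $2^{O((\log m)^{7/8}\log\log m)}(\mathrm{OPT}+m)$ crossings, which gives the ratio $2^{O((\log n)^{7/8}\log\log n)}\Delta^{O(1)}$ for the crossing number.

**New results.**

**Theorem 1.** There is a randomized polynomial-time algorithm that, given a simple $n$-vertex graph $G$ of maximum degree $\Delta$, with high probability draws it with at most $(\Delta\log n)^{O(1)}\operatorname{cr}(G)$ crossings.

**Theorem 2.** MCNwRS has a randomized polynomial-time $(\log m)^{O(1)}$-approximation on multigraphs of arbitrary degree. The same holds if the orientation at every vertex is prescribed.

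Theorem 1 also strengthens Theorem 1.1 of [CMT]. Add the crossed edges of our drawing to the given planarizing set $E'$. The drawing whose existence is asserted there is then computed, and its cost does not depend on $|E'|$.

The odd crossing number $\operatorname{ocr}(G)$ is the least number of pairs of edges that cross an odd number of times in a drawing. The pair crossing number $\operatorname{pcr}(G)$ counts pairs that cross at all, so $\operatorname{ocr}\le\operatorname{pcr}\le\operatorname{cr}$. The best converse bounds we know of are $\operatorname{cr}=O(\operatorname{ocr}^2)$, by Pach and Tóth [PT], and $\operatorname{cr}=O(\operatorname{pcr}^{3/2})$, by Solé Pi [SP].

**Theorem 3.** There is an absolute constant $c$ such that every graph satisfies $\operatorname{cr}(G)=O\big(\operatorname{ocr}(G)\log^{c}(\operatorname{ocr}(G)+2)\big)$.

We do not optimize exponents. Removing the dependence on $\Delta$ from Theorem 1 remains open.

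**Method and credit.** Without looking at the rotation system, we randomly reduce the graph to one-vertex graphs, which are easy to draw. The reduction has three stages, and each loses a polylogarithmic factor only once.

Several ideas come from [CT]: splitting an instance along a cut with a common edge order, routing on both sides of that cut, using Gomory–Hu cuts, and the dichotomy between clusters with a good centre and clusters with many crossings. We track crossing parities, as in Hanani–Tutte theory [Han, PSS]. The new ingredients are a lossless contraction along flows (Lemmas 6 and 8), a short proof of the dichotomy by Frostman's argument (Lemma 7), and the decompositions of Sections 6 and 7.

## 2. Preliminaries

Graphs may have loops and parallel edges. Fix $m\ge2$. The input graph and all pieces derived from it have at most $m$ edges and $m+1$ vertices. The notation $\tilde O$ hides a fixed power of $\log m$. Logarithms are base 2.

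For a vertex set $A$, let $\bar A$ be its complement, $E(A)$ the edges inside it, and $\delta A$ the edges leaving it. The graph $H/A$ is obtained by deleting $E(A)$ and identifying $A$ to one vertex. The *cutwidth* of a vertex order is the largest $|\delta Z|$ over its prefixes $Z$.

A *measure* $\mu$ is a nonnegative function on vertices, with total $|\mu|$. It is *$\beta$-linked* in a graph if
$$\min\{\mu(Z),\mu(\bar Z)\}\le\beta|\delta Z|\quad\text{for all }Z.$$
By max-flow min-cut, this says that every zero-sum demand $b$ with $|b|\le\mu$ pointwise can be routed with congestion $\beta$.

For $v\in A$, let $\partial_A(v)$ count the edges of $\delta A$ at $v$. The set $A$ is *$\beta$-linked* if $\partial_A$ is $\beta$-linked in $H[A]$. If $H$ is connected, such a set induces a connected graph.

We use the following published results. All algorithms in them run in polynomial time.

**(T1)** [LR] If $\mu\ne0$ is $\beta$-linked, one can compute a distribution on paths whose ends are independent with law $\mu/|\mu|$, and which uses each edge with probability $O(\beta\log m)/|\mu|$. Also, given any $\mu$ and $\theta>0$, one can either find a nontrivial cut with $|\delta Z|\le\theta\min\{\mu(Z),\mu(\bar Z)\}$ or conclude that $\mu$ is $O(\theta^{-1}\log m)$-linked.

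**(T2)** [Räc, HHR] For a connected loopless graph one can compute a rooted tree $\tau$ of height $h=O(\log m)$ whose leaves are the vertices, with the following property. Give the tree edge above the leaf set $C$ capacity $|\delta C|$. Every multicommodity demand between leaves that is routable in $\tau$ is routable in the graph with congestion $\alpha=\tilde O(1)$.

**(T3)** [Kar] In a $\kappa$-edge-connected graph, keep each edge independently with probability $p=\min\{1,c_0\log m/\kappa\}$, where $c_0$ is a suitable constant. With probability at least $1/2$, every cut of size $s$ keeps between $ps/2$ and $2ps$ edges.

**(T4)** [GVY] For Boolean constraints of the forms $s_u=s_v$ and $s_u\ne s_v$ on $N$ variables, the minimum number of violated constraints has an $O(\log N)$-approximation.

**(T5)** [Han] Every drawing of $K_5$ has two independent edges that cross an odd number of times.

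**(T6)** [CMT, Theorem 1.3] From a simple $n$-vertex graph $G$ of maximum degree $\Delta$ one can compute an MCNwRS instance of optimum at most $(\Delta\log n)^{O(1)}\operatorname{cr}(G)$. Any solution of value $X$ can be converted into a drawing of $G$ with at most $(\Delta\log n)^{O(1)}(X+\operatorname{cr}(G))$ crossings.

### Hubs

Call the internal nodes of $\tau$ *hubs*. Each graph edge determines a path in $\tau$, and the capacity of a tree edge is the number of these paths using it.

For a hub $t$, let $D_t$ be the total capacity at $t$. Let $\mu_t(v)$ count the graph edges at $v$ whose paths pass through $t$. Then $|\mu_t|=D_t$ and $\mu_t\le\deg$. Along these paths, $\mu_t$ can be routed to $t$ in $\tau$ with congestion 1. All the $\mu_t$ can be so routed simultaneously with congestion $2h$.

For a set $U$ of tree nodes, let $\tau(U)$ be the capacity leaving it. By (T2) and max-flow min-cut, every vertex set $Z$ has an extension $Z^+$ by hubs with $\tau(Z^+)\le\alpha|\delta Z|$. Consequently
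$$\mu_t(Z)\le\alpha|\delta Z|\ \text{ if }t\notin Z^+,\qquad \mu_t(\bar Z)\le\alpha|\delta Z|\ \text{ if }t\in Z^+.\tag{1}$$

### Two facts about linked sets

**Lemma 4.** There is $\beta_0=O(\log^2m)$ for which (a) holds.

(a) Given a graph and a measure $\mu$, one can partition the vertices in polynomial time so that at most $|\mu|/20$ edges join different parts, and $\mu+\partial_S$ is $\beta_0$-linked inside each part $S$.

(b) Given an order of cutwidth $w$ and disjoint $\beta$-linked sets, one can compute an order of cutwidth at most $(1+\beta)w$ for the graph with these sets contracted.

*Proof.* (a) Put $\theta=1/(100\lceil\log(m+1)\rceil)$. Apply (T1) inside each part $S$, with the measure $\mu+\partial_S$, and split whenever a cut is found. Consider
$$\sum_S(\mu(S)+|\delta S|)(1+5\theta\log|S|).$$
This starts at most $1.05|\mu|$ and is always at least $|\mu|$. In a split along $s$ edges, the side with fewer vertices has old measure at least $s/\theta$, which lowers the sum by at least $5s$. The new boundary adds at most $4s$. So at most $|\mu|/20$ edges are cut in total.

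(b) Place each set $A$ at the position of a $\partial_A$-median vertex. For a prefix $Z$, this moves at most $\beta|E(A)\cap\delta Z|$ ends of surviving edges across the cut. Sum over the sets. ∎

## 3. Certificates and plans

From now on a rotation system $\rho$ specifies a *clockwise* order of the half-edges at each vertex. Replacing vertices by discs and edges by bands gives an oriented surface. Its first homology over $\mathbb F_2$ is the cycle space $\mathcal Z(H)\subseteq\mathbb F_2^{E(H)}$. Let $\iota$ be its mod 2 intersection form.

Deleting edges restricts $\iota$. Contracting a non-loop edge merges two discs along a band. This defines the rotation at the new vertex and preserves $\iota$. In a one-vertex graph, $\iota(e,f)=1$ exactly when the ends of the loops $e,f$ alternate.

A *certificate* for $(H,\rho)$ is a symmetric 0/1 matrix $x$ with zero diagonal, indexed by edges, whose bilinear form $x(\cdot,\cdot)$ over $\mathbb F_2$ agrees with $\iota$ on $\mathcal Z(H)$. A certificate restricts to a certificate of any subgraph.

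*Certificates are exactly the crossing-parity matrices of drawings realizing $\rho$*, with self-crossings allowed and ignored. Indeed, a drawing thickens to an immersion of the surface in the sphere, where two closed curves meet an even number of times. The meetings of two cycles are those counted by $\iota$ together with those caused by edge crossings. So the parity matrix is a certificate.

Conversely, two certificates differ by an alternating form vanishing on $\mathcal Z(H)\times\mathcal Z(H)$. The annihilator of $\mathcal Z(H)$ is spanned by the vertex cuts $\delta\{v\}$, so the difference is a sum of forms $e\wedge\delta\{v\}$. Each of these is realized by passing the edge $e$ over the vertex $v$.

For nonnegative edge weights $w$ and a vertex set $A$, define the real numbers
$$Q_x(w)=\sum_{a,b}x_{ab}w(a)w(b),\qquad \|x\|=Q_x(1),\qquad N_x(A)=\sum_{a\in E(A)}\sum_b x_{ab}.$$

We reduce instances by two operations.

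* **Contracting a forest.** All other edges are kept, possibly as loops. A drawing of the result gives a drawing of the original with no new crossings, by restoring each tree inside a small disc.
* **Splitting at $A$ along $T$.** Here $T\subseteq H[A]$ is a tree containing the inner end of every edge of $\delta A$. The *outer piece* is $H/A$, with the rotation obtained by deleting $E(A)\setminus T$ and contracting $T$. The *inner piece* is $H/\bar A$. It keeps the rotations on $A$, and its new vertex $r$ gets the reverse of the cyclic order just obtained on $\delta A$. Spherical drawings of the two pieces can be glued with no new crossings, after removing small discs around the two new vertices.

A *plan* is a sequence of these operations after which every piece has one vertex. A plan does not refer to $\rho$. Let $\operatorname{cost}(\rho)$ be the total number of alternating pairs of loops in the final pieces. Drawing loops as chords of the disc complementary to the vertex, and then undoing the operations, realizes $\rho$ with $\operatorname{cost}(\rho)$ crossings.

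**Theorem 5.** For a connected loopless graph $G$, one can sample a plan in expected polynomial time such that, for every rotation system $\rho$ and every certificate $x$ of $(G,\rho)$,
$$\mathbb E\operatorname{cost}(\rho)=\tilde O(\|x\|).$$

Sections 4–7 prove this theorem. Certificates appear only in the analysis.

## 4. Routers

Let $\mu$ be a measure on a graph $J$. Consider a random rooted forest in $J$ containing the support of $\mu$, and let $P_v$ be the path from $v$ to its root. The forest is a *router for $\mu$ with load* $\ell:E(J)\to\mathbb R_{\ge0}$ if:

**(R1)** $\sum_v\mu(v)\Pr[a\in P_v]\le\ell(a)$ for every edge $a$.

**(R2)** $\sum_{u,v}\mu(u)\mu(v)\Pr[x(P_u,P_v)=1]\le Q_x(\ell)$ for every certificate $x$ of every rotation system of $J$.

It is a *tree router* if it always consists of one tree.

**Lemma 6.** If a flow $f$ routes $\mu$ to a set of sinks, then one can efficiently sample a router for $\mu$ with load $|f|$ whose roots are sinks.

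*Proof.* We may assume that $f$ is acyclic and that no flow leaves a sink. Each vertex with positive outflow independently chooses one outgoing edge, with probability proportional to its flow. This is the usual rounding to a confluent flow [CRS]. Flow conservation gives (R1).

For (R2), it suffices to prove
$$\Pr[x(P_u,P_v)=1]\le\sum_{a,b}x_{ab}\Pr[a\in P_u]\Pr[b\in P_v].\tag{2}$$
Use backward induction in a topological order with the sinks last. If $u=v$, or both are sinks, the left side is zero.

Otherwise assume that $u$ precedes $v$. Then $P_u=a+P_{u'}$ for the random edge $a=uu'$ chosen by $u$. This choice is independent of the choices at all later vertices. Conditional on $a$, the left side of (2) is at most
$$\sum_bx_{ab}\Pr[b\in P_v]+\Pr[x(P_{u'},P_v)=1].$$
Apply the induction hypothesis and average over $a$. ∎

**Lemma 7.** There is $L=\tilde O(1)$, $L\ge 1$, with the following property. Let $J$ be connected and loopless, and let a flow $f_0$ route a measure $\nu\neq0$ to a $\beta$-linked measure $\mu$, for any $\beta>0$. Then one can efficiently sample a tree router for $\nu$ with load $|f_0|+L\beta$.

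*Proof.* Let $k=|\mu|$. We construct a random vertex $z$ and a flow $g$ routing $\mu$ to $z$ such that one of the following holds.

(i) $\mathbb E\,g(a)^2\le(L\beta)^2$ for all edges $a$.

(ii) $\mathbb E|g(a)|\le L\beta$ for all edges $a$, and every certificate of $J$ satisfies $k^2\le(L\beta)^2\|x\|$.

Then apply Lemma 6 to $f_0+g$. Property (R1) follows in both cases. In case (i), (R2) follows from Cauchy–Schwarz. In case (ii), it follows because its left side is at most $k^2$.

If some vertex has measure at least $k/2$, take it as $z$. Linkedness gives a flow of congestion $\beta$, and (i) holds.

Otherwise, take the tree $\tau$ of $J$ and re-root it at a hub $t_0$ such that every component of $\tau-t_0$ has measure at most $k/2$. Below, $C$ ranges over the leaf sets under the edges of the re-rooted tree. Each vertex lies in at most $2h$ of them, and $\mu(C)\le\beta|\delta C|$.

Take the random path from (T1). It uses each edge with probability at most $p=O(\beta\log m)/k$, and we may assume $p\ge\beta/k$. To meet $C$, the path must start in $C$ or use $\delta C$. So it meets $C$ with probability at most $q_C=2p|\delta C|$. Temporarily give the edge above $C$ capacity $q_C^2$, and compute a maximum flow from $t_0$ to the leaves.

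*Case 1: the value is at least $1/30$.* Choose the leaf $z$ in proportion to the flow it receives. Then $\Pr[z\in C]\le30q_C^2$.

Return to the original capacities. Put $\sigma_t=\mu_t/D_t$ for hubs, and let $\sigma_v$ be the unit mass at $v$ for leaves. For the edge above $C$, with parent $t$ and child $t'$, demand that $|\delta C|\sigma_t$ be routed to $|\delta C|\sigma_{t'}$. Routing via $t$ and $t'$ satisfies all these demands in $\tau$ with congestion $2h+1$. By (T2), they are met by flows $\varphi_C$ in $J$ with
$$\sum_C|\varphi_C(a)|\le(2h+1)\alpha.$$

The measure $\mu$ can be routed to $t_0$ in $\tau$ with congestion $\beta$. In particular $k\le\beta D_{t_0}$. Hence a flow $g_0$ in $J$ routes $\mu$ to $k\sigma_{t_0}$ with congestion $2\alpha\beta$. Put
$$g=g_0+\sum_{C\ni z}\frac{k}{|\delta C|}\varphi_C.$$
This routes $\mu$ to $z$. By Cauchy–Schwarz,
$$\mathbb E(g-g_0)(a)^2\le2h\sum_C30q_C^2\frac{k^2}{|\delta C|^2}\varphi_C(a)^2\le240h\,(pk)^2(2h+1)^2\alpha^2.$$
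So (i) holds for a suitable $L$.

*Case 2: the value is less than $1/30$.* A minimum cut gives a cover of $V(J)$ by sets $C$ with $\sum q_C^2<1/30$. Thus two independent random paths share a vertex with probability less than $1/30$.

Choose five independent vertices with law $\mu/k$. Join each pair by a random path conditioned on those ends. This maps $K_5$ into $J$. Each of its 15 pairs of independent edges becomes a pair of independent random paths.

Given a certificate $x$, draw $K_5$ along these paths in a drawing with parity matrix $x$, and perturb to general position. By (T5), one of the 15 pairs $P,P'$ shares a vertex or has $x(P,P')=1$. Therefore
$$1\le15\,(1/30+p^2\|x\|),$$
so $k^2\le30(pk)^2\|x\|$.

Choose $z$ with law $\mu/k$, and let $g$ be $k$ times the mean flow of a random path conditioned to end at $z$. Then $\mathbb E|g(a)|\le pk$, and (ii) holds. ∎

**Lemma 8 (contraction).** Let $x$ be a certificate of $(H,\rho)$, and let $w\ge0$ be edge weights. Let $\mu(v)$ be the total weight of the half-edges at $v$. In disjoint induced subgraphs $H[A_i]$, sample independent routers for $\mu|_{A_i}$. Let $\ell$ be their combined load, extended by zero.

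Delete the non-forest edges of weight zero, contract the forests, and discard isolated vertices. The result has a certificate $x'$ with
$$\mathbb E\,Q_{x'}(w)\le Q_x(w+\ell).$$

*Proof.* Put $P_v=0$ outside the sets $A_i$. For a surviving edge $e=uv$, put $\hat e=e+P_u+P_v$. The map $e\mapsto\hat e$ lifts cycles of the contracted graph to the corresponding cycles of $H$. So $x'_{ef}=x(\hat e,\hat f)$ is a certificate.

Expand $x(\hat e,\hat f)$ into nine terms and bound it by their real sum. Multiply by $w(e)w(f)$, sum, and take expectations. The edge–edge terms total at most $Q_x(w)$. By (R1), the edge–path terms total at most $2\sum x_{ab}w(a)\ell(b)$. The path–path terms total at most $Q_x(\ell)$, by (R2) within one $A_i$, and by independence and (R1) between different ones. ∎

**Lemma 9 (inner piece).** Let $x$ be a certificate of a connected loopless $(H,\rho)$. Suppose $\bar A$ is $\tilde O(1)$-linked, and $T$ is a tree router for $\partial_A$ in $H[A]$ with load $\tilde O(1)$. Then the inner piece $J$ of the split at $A$ along $T$ has a certificate of expected norm $\tilde O(N_x(A))$.

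*Proof.* Apply (T1) to $\partial_{\bar A}$ in $H[\bar A]$. By conditioning on endpoints, we get random paths $R_e$, for $e\in\delta A$, from the outer end of $e$ to one common random vertex. Each edge lies on $\tilde O(1)$ of them in expectation.

Define a symmetric matrix $x^0$ on $E(J)=E(A)\cup\delta A$ by
$$x^0_{ab}=x_{ab},\qquad x^0_{ae}=x(a,e+R_e),\qquad x^0_{ef}=0\qquad(a,b\in E(A),\ e,f\in\delta A).$$
Fix the paths $R_e$ so that $\|x^0\|=\tilde O(N_x(A))$.

A cycle $\zeta\in\mathcal Z(J)$ uses an even number of edges of $\delta A$. Adding their paths $R_e$ therefore extends it to a cycle of $H$. Its intersection number with a cycle inside $A$ depends only on the rotations on $A$. Hence $x^0$ agrees with $\iota_J$ on $\mathcal Z(H[A])\times\mathcal Z(J)$.

For $e\in\delta A$, let $P_e$ be the path in $T$ from its inner end to the root. Let $\mathcal Z_T$ consist of the sums of an even number of the vectors $e+P_e$. Then $\mathcal Z(J)=\mathcal Z(H[A])+\mathcal Z_T$. Moreover, $\iota_J$ vanishes on $\mathcal Z_T\times\mathcal Z_T$: contracting $T$ in $T\cup\delta A$ leaves two vertices with opposite rotations, which can be drawn without crossings.

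Put $y_{ef}=x^0(e+P_e,f+P_f)$ for $e,f\in\delta A$, and put $y=0$ elsewhere. Then $x^0+y$ vanishes on $\mathcal Z_T\times\mathcal Z_T$ and agrees with $x^0$ on $\mathcal Z(H[A])\times\mathcal Z(J)$. So it is a certificate.

Finally, $y_{ef}=x^0(e,P_f)+x^0(P_e,f)+x(P_e,P_f)$. Properties (R1) and (R2) give $\mathbb E\|y\|=\tilde O(\|x^0\|)$. ∎

## 5. Flat graphs

A connected loopless graph $K$ is *flat at scale $k>0$* if it comes with a vertex order and a nonempty family of disjoint vertex sets, called *cores*, such that:

**(F1)** The order has cutwidth $\tilde O(k)$.

**(F2)** For each core $B$, the measure $\deg_K$ is $\beta_0$-linked in $K[B]$.

**(F3)** Every cut that splits no core and has a core on each side has at least $k/6$ edges.

**(F4)** Every set $U$ disjoint from the cores has $\deg_K(U)\le20|\delta U|$.

**Proposition 10.** Theorem 5 holds for flat graphs.

*Proof.* We perform three forest contractions, stopping early if only one vertex remains. Each multiplies the expected norm of the certificate by $\tilde O(1)$. This suffices, since a certificate of a one-vertex graph counts each alternating pair twice.

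*Step 1.* In each core, contract an independent tree router for $\deg_K$ from Lemma 7. These trees span the cores. Lemma 8, with $w=1$, bounds the new certificate. By Lemma 4(b), the new graph has an order of cutwidth $w_1=\tilde O(k)$. Call the contracted cores *sinks*. Every other vertex has no loops, and so has degree at most $2w_1$.

*Step 2.* By (F4), a flow $f$ of congestion 20 sends $\deg(v)$ units from each non-sink $v$ to the sinks. Take $f$ acyclic, with no flow leaving a sink, and contract the forest from Lemma 6. Lemma 8 bounds the loss by $21^2$. Only sinks remain. We claim that, with probability at least $1/2$, their inherited order has cutwidth at most
$$w_2=41w_1+4000w_1\ln(2m).$$

Fix a prefix cut, which assigns a side to every vertex. Process the non-sinks in reverse topological order. Each makes its random choice and adopts the current side of the chosen neighbour. Let
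$$\Psi=\#\{\text{edges currently cut}\}+2\sum_{\substack{a\text{ currently cut}\\ \text{tail of }a\text{ unprocessed}}}|f(a)|.$$
Initially $\Psi\le41w_1$. At the end, $\Psi$ is the size of the corresponding cut after contraction.

Suppose $v$ has outflow $F\le20\deg(v)\le40w_1$, of which a fraction $q$ is on currently cut edges. Processing $v$ removes $2qF$ from $\Psi$. With probability $q$, the vertex changes side, which adds at most
$$\deg(v)+2(F-\deg(v))\le1.95F.$$
Put $t=1/(4000w_1)$, so that $tF\le1/100$. The conditional expectation of $e^{t\Psi}$ is multiplied by at most
$$\exp\big(q(e^{1.95tF}-1-2tF)\big)\le1.$$
Markov's inequality bounds the probability that finally $\Psi>w_2$ by $1/(2m)$. A union bound over prefixes proves the claim.

Resample until the cutwidth is at most $w_2$. This at most doubles the expected norm.

*Step 3.* By (F3), the graph now has edge connectivity at least $k/6$. Sample its non-loop edges as in (T3), so $p=\tilde O(1/k)$.

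Recursively bisect the vertex order into intervals, with depth $D=\lceil\log(m+1)\rceil$. Assign each non-loop edge to the smallest interval containing both ends. Process the intervals bottom-up, adding each sampled edge to a forest $T$ if it creates no cycle. (Recursive bisection is used similarly in [Kol].)

Suppose the event in (T3) holds. Then $T$ is a spanning tree. Each interval is assigned at most $2pw_2$ sampled edges, because they cross its midpoint. The tree path of a sampled edge uses only edges assigned to its interval or to subintervals. Thus every fundamental cut of $T$ has at most $2pw_2D$ sampled edges, and hence at most $\Lambda=4w_2D$ edges in all.

Resample until $T$ is spanning and its fundamental cuts have size at most $\Lambda$. Then contract $T$. As in Lemma 8, evaluating the current certificate $x$ on fundamental cycles gives a new certificate. An edge $a$ lies on at most $1+\Lambda\mathbf 1[a\text{ sampled}]$ of these cycles. Since $x$ has zero diagonal, distinct edges are sampled independently, and resampling costs at most a factor 2, the expected new norm is at most
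$$2(1+p\Lambda)^2\|x\|=\tilde O(\|x\|).\qquad∎$$

## 6. Tame graphs

Let $J$ be connected and loopless, with at least two vertices. Call $J$ *tame* if it comes with a vertex order and a $\frac12$-linked measure $\mu$, with $0<|\mu|\le m$, such that every induced subgraph $J[S]$ has cutwidth $\tilde O(d(S))$ in that order. Here
$$d(S)=|\delta S|+\mu(S).$$
Thus $d$ is the cut function after adding a virtual sink joined to each $v$ with capacity $\mu(v)$. Linkedness gives
$$\mu(S)\le|\mu|/2\quad\Longrightarrow\quad\mu(S)\le\tfrac12|\delta S|\ \text{ and }\ d(S)\le\tfrac32|\delta S|.\tag{3}$$

**Proposition 11.** Theorem 5 holds for tame graphs.

*Proof.* We build a laminar family of *clusters*, starting from $V=V(J)$.

**Partitioning a cluster.** Let $C$ be a cluster, and put $k=d(C)$. Inductively, $k=|\mu|$ if $C=V$, and $k\le|\mu|/2$ otherwise. Starting from singletons, we maintain a partition of $C$ in which every non-singleton part $S$ satisfies
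$$d(S)\le k/2,\qquad \partial_S+\mu\text{ is }\beta_0\text{-linked in }J[S].\tag{4}$$
In particular, there are always at least two parts. The *torso* $K$ is obtained by contracting each part, and contracting $\bar C$ to a vertex $r$ if $C\ne V$. We identify sets of parts with their unions.

Each of the following two moves decreases the number of edges between parts, so at most $m$ moves occur.

*Move 1.* Suppose a non-singleton part $S$ lies in a union $U$ of parts with $d(U)<d(S)$. Choose such a $U$ minimizing $d(U)$, by a minimum cut computation, and merge it into one part. Some edge joins $S$ to $U\setminus S$, since otherwise $d(U)\ge d(S)$.

We check that $U$ satisfies (4). Contract the old parts and identify $\bar C$ with the virtual sink. A maximum flow from $S$ to the sink saturates the real and virtual boundary of $U$. Given a zero-sum demand bounded by $\partial_U+\mu$, scale the flow paths by factors in $[-1,1]$ to carry it to and from $S$. What remains inside each old part $S'$ is a zero-sum demand bounded by $\partial_{S'}+\mu$. It can be routed there with congestion $\beta_0$.

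*Finding cores, and Move 2.* When Move 1 is unavailable, start with the single core $\{r\}$, or with no core if $C=V$. While some set $U_0$ violates (F4), which can be tested by a minimum cut, do the following.

Apply Lemma 4(a) to $K[U_0]$ with the measure $\deg_K$. The resulting sets have total boundary in $K$ less than $\frac3{20}\deg_K(U_0)$. So one of them, $B$, has $|\delta B|<\frac3{20}\deg_K(B)$. It follows that
$$|E_K(B)|>2|\delta B|.$$
Compute a union $U\supseteq B$ of parts minimizing $d(U)$. If $d(U)>k/4$, add $B$ as a core.

Otherwise $\mu(B)\le k/4\le|\mu|/4$, so (3) gives
$$d(U)\le d(B)\le\tfrac32|\delta B|<|E_K(B)|.$$
In this case perform *Move 2*: repartition $J[U]$ by Lemma 4(a) with the measure $\partial_U+\mu$. This leaves at most $d(U)/20$ edges between parts inside $U$, which is fewer than before. Each new part has $d(S)\le1.05\,d(U)\le k/2$, so (4) holds. Discard the cores and return to Move 1.

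When this process ends, the non-singleton parts become the children of $C$. A proper cluster has $d\ge1$, and $d$ halves at each level. So the family has depth $O(\log m)$.

**Every torso is flat at scale $k$.** Properties (F2) and (F4) hold by construction. There is a core, since otherwise $V(K)$ would violate (F4). For (F1), put $r$ first, use tameness on $C$, and apply Lemma 4(b).

For (F3), let $U$ be the side of the cut not containing $r$. If $C=V$, let it be the side of smaller measure. In both cases $\mu(U)\le|\mu|/2$. Since $U$ contains a core other than $\{r\}$, we have $d(U)>k/4$. Now (3) gives $|\delta U|\ge k/6$.

**The complement of every cluster is linked.** We prove the following by induction down the family.

> (∗) There is a flow in $J[\bar C]$ of congestion at most $\beta_0$ in which the outer end of each edge of $\delta C$ sends one unit, and each vertex $v$ absorbs at most $\mu(v)$.

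This is vacuous for $V$. Let $S$ be a child of $C$. Since Move 1 is unavailable, the network used in that move has a flow from $S$ to the sink saturating all edges at $S$. Extend this flow through the other parts using (4). At most one unit enters $\bar C$ along each edge of $\delta C$, and it can be continued using (∗) for $C$. These extensions use disjoint sets of edges, so (∗) holds for $S$ with the same $\beta_0$.

Now partition $\bar C$ into $Z,Z'$ with $\mu(Z)\le\mu(Z')$. Put $o=|E(Z,C)|$ and $i=|E(Z,Z')|$. By (∗) and (3),
$$o\le\beta_0i+\mu(Z)\le\beta_0i+(o+i)/2.$$
So $\bar C$ is $(2\beta_0+1)$-linked.

**The plan.** For each proper cluster $C$, independently sample a tree router $T_C$ for $\partial_C$ in $J[C]$, with load $L\beta_0$. Split at all proper clusters, top-down, along these trees. The resulting pieces are the torsos.

Let $x$ be a certificate of $J$. For a proper cluster $C$, the piece $J/\bar C$ has the same rotations as if it had been split directly from $J$. By Lemma 9, it has a certificate of expected norm $\tilde O(N_x(C))$. For $C=V$, use $x$ itself.

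Condition on $T_C$ and apply Lemma 8 to the children, with weight 0 inside them and weight 1 elsewhere. This gives the torso a certificate of expected norm $\tilde O(N_x(C))$. The depth bound implies $\sum_CN_x(C)=O(\log m)\|x\|$. Finish each torso by Proposition 10. ∎

## 7. General graphs: proof of Theorem 5

We repeatedly split off tame inner pieces. There may be many rounds, so we use edge weights to make their costs telescope. Put
$$\gamma=\frac1{100(\lceil\log(m+1)\rceil+1)},\qquad \epsilon=\frac\gamma{12L},\qquad \eta=\frac\epsilon\alpha,$$
where we assume $\alpha\geq 1$.

Let $H$ be the current outer piece, initially $G$. The *mass* of a vertex of $H$ is the number of original vertices it represents. A vertex of a set $A$ is *heavy in $A$* if it has more than half the mass of $A$.

Initially every edge has weight $\omega=2$. When we split at $A$, we multiply by $1-3\gamma$ the weight of each edge of $\delta A$ whose inner end is not heavy in $A$. Call the new weights $\omega'$, with $\omega'=0$ on $E(A)$. Each end of an edge causes at most $\log(m+1)$ reductions, since its mass doubles each time. Thus surviving edges always have weights in $[1,2]$.

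**Lemma 12.** Let $H$ be connected and loopless, with at least two vertices and with weights in $[1,2]$. In polynomial time one can either exhibit $H$ as tame, or find $A\subsetneq V(H)$ with $|A|\ge2$ such that:

(a) $\bar A$ is 4-linked.

(b) The measure $\nu$, where $\nu(v)$ is the $\omega'$-weight of the edges of $\delta A$ at $v$, has an efficiently sampleable tree router in $H[A]$ with load $(1-\gamma/2)\omega$.

(c) $H/\bar A$ is tame.

*Proof of Theorem 5 from Lemma 12.* Split at $A$ along the router in (b), and repeat on the outer piece until it is tame.

Let $x$ be the current certificate. Lemma 8 gives the outer piece a certificate $x'$ with
$$\mathbb E\,Q_{x'}(\omega')\le Q_x\big(\omega'+(1-\gamma/2)\,\omega\mathbf 1_{E(A)}\big)\le Q_x(\omega)-\frac\gamma2N_x(A).\tag{5}$$
Since $\nu\ge\partial_A$, the same tree is a router for $\partial_A$ with load 2. By (a) and Lemma 9, the inner piece has a certificate of expected norm $\tilde O(N_x(A))$.

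If $x_0$ is the initial certificate, then initially $Q_{x_0}(\omega)=4\|x_0\|$. Summing (5), the expected total of $N_x(A)$ over all rounds is at most $8\|x_0\|/\gamma$. The last outer piece has a certificate of expected norm at most $4\|x_0\|$. So all the tame pieces together have expected norm $\tilde O(\|x_0\|)$. Apply Proposition 11 to each. ∎

### Proof of Lemma 12

Compute $\tau$ for the unweighted graph $H$. Form a network on the nodes of $\tau$, consisting of $H$ with capacities $\omega$ and $\tau$ with its capacities multiplied by $\eta$. Write $\operatorname{cap}(U)$ for its cut function, and $\lambda(u,v)$ for the minimum $u$–$v$ cut value. Two distinct hubs $u,v$ are *separable* if
$$\lambda(u,v)<\tfrac\eta4\min\{D_u,D_v\}.$$
We first assume that a separable pair exists. The other case is handled with (c).

**Choosing $A$.** Among all separable ordered pairs $(z,z')$ and minimum $z$–$z'$ cuts $X_0\ni z$, choose one with $|X_0|$ smallest.

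By the Gomory–Hu uncrossing lemma [GH], any two nodes of $X_0$ have a minimum cut with one side properly contained in $X_0$. Hence no two hubs of $X_0$ are separable.

We may assume that $z$ maximizes $D_z$ among the hubs of $X_0$. Indeed, a different maximizer $z_0$ has $\lambda(z_0,z)\ge\eta D_z/4>\operatorname{cap}(X_0)$. So $X_0$ is also a minimum $z_0$–$z'$ cut, and that pair is separable.

Introduce vertex penalties $\pi$, initially zero. Let $X$ be the inclusion-minimal minimizer of
$$\operatorname{cap}(X)+\pi(X)\qquad(z\in X,\ z'\notin X),\tag{6}$$
and let $A=X\cap V(H)$. If $A$ has an unpenalized heavy vertex $v$, set $\pi(v)=18\gamma\lambda(v,z')$ and recompute. Stop when there is none. Each computation is a minimum cut.

By submodularity, the successive sets $X$ decrease, starting from $X_0$. If the newly penalized vertex stays in $A$, it is still heavy and we stop. Otherwise the mass of $A$ halves. So at most $\log(m+1)+1$ vertices are penalized, and
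$$\pi(U)\le\operatorname{cap}(U)/5\qquad\text{whenever }z'\notin U.\tag{7}$$
Put $k=\omega(\delta A)$. Comparing $X$ with $X_0$ in (6) gives
$$k\le\operatorname{cap}(X)\le\tfrac65\lambda(z,z')<\tfrac\eta2\min\{D_z,D_{z'}\}.\tag{8}$$
Therefore $\mu_z(A)\ge D_z-\tau(X)>D_z/2\ge|\delta A|$. Since $\mu_z\le\deg$, the set $A$ contains an edge. Similarly, so does $\bar A$.

We need two further observations.

First, let $Z_1,Z_2$ partition $A$ and put $t=z$, or let them partition $\bar A$ and put $t=z'$. Let $i=\omega(E(Z_1,Z_2))$. Then
$$t\in Z_1^+\cap Z_2^+\quad\Longrightarrow\quad k\le2\epsilon i.\tag{9}$$
Indeed, (1) gives $D_t\le\mu_t(\bar Z_1)+\mu_t(\bar Z_2)\le\alpha(k+2i)$. By (8), $k\le\epsilon(k+2i)/2$.

Second, every $v\in A$ satisfies
$$\omega(E(v,\bar A))\le3\lambda(v,z').\tag{10}$$
To see this, let $U\ni v$ be a minimum $v$–$z'$ cut. Comparing $X$ with $X\cup U$ in (6) shows that the capacity between $X$ and $U\setminus X$ is at most $\operatorname{cap}(U)+\pi(U)\le2\operatorname{cap}(U)$. All other edges from $v$ to $\bar A$ leave $U$.

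**Proof of (a).** Let $Z_1,Z_2$ partition $\bar A$, with weight $i$ between them. If $z'\in Z_1^+\cap Z_2^+$, then (9) suffices.

Otherwise assume $z'\notin Z_1^+$, and put $o=\omega(E(Z_1,A))$. We have $\eta\tau(Z_1^+)\le\epsilon(o+i)$. Comparing $X$ with $X\cup Z_1^+$ in (6), and using (7), gives
$$o\le i+\epsilon(o+i)+(1+\epsilon)(o+i)/5.$$
Hence $\partial_{\bar A}(Z_1)\le o\le2i\le4|E(Z_1,Z_2)|$.

**Proof of (b).** For $Z\subseteq A$, write $o=\omega(E(Z,\bar A))$ and $i=\omega(E(Z,A\setminus Z))$. We claim that
$$\nu(Z)\le(1-\gamma)i+\eta\mu_z(Z).\tag{11}$$

Suppose first that $z\notin Z^+$. Comparing $X$ with $X\setminus Z^+$ in (6) gives
$$o+\pi(Z)\le i+\epsilon(o+i),\qquad\text{and in particular }o\le2i.\tag{12}$$
The heavy vertex of $A$, if there is one, is penalized. So (10) gives $\nu(Z)\le(1-3\gamma)o+\pi(Z)/2$. By (12), $(1-\gamma)o+\pi(Z)\le(1+\gamma)i$. Multiplying this by $1-2\gamma$ yields $\nu(Z)\le(1-\gamma)i$.

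Suppose instead that $z\in Z^+$. We use $\nu(Z)\le k$. If $o+i\ge3k$, then $i\ge2k$, and (11) follows. Otherwise (1) and (8) give $\mu_z(Z)\ge D_z-3\alpha k\ge D_z/2$, so $\eta\mu_z(Z)\ge k$. This proves (11).

By max-flow min-cut, a flow $f_0$ in $H[A]$ with $|f_0|\le(1-\gamma)\omega$ routes $\nu$ to a measure $\mu'\le\eta\mu_z$.

The measure $\mu'$ is $6\epsilon$-linked in $H[A]$. Indeed, let $Z_1,Z_2$ partition $A$, with weight $i\le2|E(Z_1,Z_2)|$ between them. If $z\in Z_1^+\cap Z_2^+$, then $|\mu'|\le k\le2\epsilon i$ by (9). Otherwise, say $z\notin Z_1^+$. Then (1) and (12) give $\mu'(Z_1)\le\epsilon(o+i)\le3\epsilon i$.

Every component of $H[A]$ has positive $\nu$-measure, hence positive $\mu'$-measure. So $H[A]$ is connected. Lemma 7 now gives a tree router with load
$$(1-\gamma)\omega+6\epsilon L\le(1-\gamma/2)\omega.$$

**Proof of (c).** Put $J=H/\bar A$. If there is no separable pair, instead put $J=H$ and $A=V(H)$, let $X$ consist of all tree nodes, and let $z$ maximize $D_z$. In both cases,
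$$\lambda(u,z)\ge\eta D_u/4\qquad\text{for every hub }u\in X\setminus\{z\}.\tag{13}$$

Let $\mu$ be the image in $J$ of $\mu_z/(2\alpha)$. By (1) it is $\frac12$-linked, and $0<|\mu|\le m$. Order $A$ by a depth-first traversal of $\tau$, and put the contracted vertex first if there is one.

Fix $S\subseteq V(J)$, and let $Z$ be its preimage in $V(H)$. Put $U=Z^+\setminus\{z\}$. If $z\in Z^+$, then $D_z\le\mu_z(Z)+\alpha|\delta Z|$ by (1). In either case,
$$\tau(U)\le2\alpha\,d(S),\qquad\operatorname{cap}(U)\le3d(S).$$

Put $Y=U\cap X$. We claim that $\operatorname{cap}(Y)\le3\operatorname{cap}(U)$.

* If there is no separable pair, then $Y=U$.
* If $z'\in U$, then $U$ separates $z'$ from $z$. So $\operatorname{cap}(X)\le\frac65\operatorname{cap}(U)$ by (8), and the claim follows by subadditivity.
* If $z'\notin U$, then submodularity and (6) give
$$\operatorname{cap}(Y)\le\operatorname{cap}(U)+\operatorname{cap}(X)-\operatorname{cap}(U\cup X)\le\operatorname{cap}(U)+\pi(U),$$
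and (7) applies.

Every edge of $J[S]$ has an end in $Y$. At most $\tau(Y)\le9d(S)/\eta$ of these edges have a tree path leaving $Y$. This includes all those at the contracted vertex.

If any other edge of $J[S]$ crosses a prefix cut of the order on $A$, its tree path passes through an ancestor $u\in Y$ of the last leaf of the prefix. There are at most $h$ such ancestors. By (13), each has
$$D_u\le4\operatorname{cap}(U)/\eta\le12d(S)/\eta.$$
So $J[S]$ has cutwidth at most $(9+12h)d(S)/\eta=\tilde O(d(S))$. ∎

## 8. Proofs of the main theorems

**Proof of Theorem 2.** Subdivide loops and treat components separately. Sample the plan of Theorem 5. An optimal drawing realizes some oriented rotation system $\rho^*$, and its parity matrix has norm at most $2\,\mathrm{OPT}$. Thus
$$\mathbb E\operatorname{cost}(\rho^*)=\tilde O(\mathrm{OPT}).$$
If orientations are prescribed, we know $\rho^*$ and use it.

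Otherwise, introduce a bit $s_v$ for the orientation of each original vertex $v$. Throughout the plan, the rotation at every vertex of every piece is the cyclic leaf order of a plane tree with the following properties. The underlying tree does not depend on the bits. Each branching node is labelled by an original vertex $v$, and its cyclic order is reversed exactly when $s_v$ is changed.

Initially these trees are stars. Deleting an edge prunes leaves, contracting an edge joins two trees, and a split creates a mirrored copy of a tree. So the description persists. Suppressing nodes of degree two keeps the trees of linear size.

For two loops in a final piece, the subtree spanned by their four ends has at most two branching nodes. Whether the loops alternate depends only on the bits labelling these nodes. It is unchanged when all the bits are flipped, since that mirrors the subtree. The alternation indicator is therefore constant, or equals $s_u\oplus s_v$ or $1\oplus s_u\oplus s_v$.

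Hence the cost is a nonnegative constant plus the number of violated constraints in an explicit, polynomial-size instance of (T4). We can find orientations of cost $O(\log m)\operatorname{cost}(\rho^*)$ and construct the corresponding drawing.

By Markov's inequality, a run finishes in polynomial time and achieves $\tilde O(\mathrm{OPT})$ crossings with constant probability. Repeat with a time limit and keep the best drawing. ∎

**Proof of Theorem 1.** Apply Theorem 2 to the instance from (T6). That instance has polynomial size, so $\log m=O(\log n)$. ∎

For graphs of maximum degree three, (T6) is unnecessary, since each vertex has only one cyclic order up to reversal.

**Proof of Theorem 3.** Theorem 5 gives constants $C,c$ such that any $m$-edge graph with rotation system $\rho$ and certificate $x$ has a drawing realizing $\rho$ with at most $C\log^c(m+2)\|x\|$ crossings. Here components are treated separately. Loops are subdivided near one end in a drawing realizing $x$, which leaves the norm unchanged.

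Fix $t$. We show by induction on the number of edges that, when $\|x\|\le t$, the bound $C\log^c(t+2)\|x\|$ holds. The removal of even edges follows the idea of [PSS].

If $x$ has no zero row, then $m\le t$ and we are done. Otherwise, let $e$ have a zero row.

If $e$ is not a loop, contract it. The remaining matrix is a certificate of the same norm. Apply induction and undo the contraction.

If $e$ is a loop at $v$, delete it and split $v$ into $v',v''$, one for the half-edges on each side of $e$. Again the remaining matrix is a certificate. No path joins $v'$ to $v''$, since it would give a cycle $\zeta$ with $x(e,\zeta)=\iota(e,\zeta)=1$.

Apply induction and draw the components separately. For the components of $v'$ and $v''$, choose the faces at the corners created by the split as outer faces. Identify $v'$ and $v''$ at these corners, and draw $e$ around one of the two components. This restores $\rho$ with no new crossings.

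Finally, take $\rho$ and $x$ from a drawing attaining $\operatorname{ocr}(G)$, so that $\|x\|=2\operatorname{ocr}(G)$. ∎
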